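\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title{Haag duality and modularity of charges in gapped quantum spin systems}
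\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study translation-invariant gapped ground states of finite-range spin systems on $\ZZ^2$ that obey an area law. By a recent theorem, the area law is automatic for limits of unique, uniformly gapped ground states of finite systems. We prove that every such state satisfies approximate Haag duality and the split property for cones, and that its cone inclusions have finite index. It follows that there are finitely many irreducible superselection sectors, and that they generate a unitary modular tensor category whose global dimension is the index of the two-cone inclusion. This category is unchanged along the gapped phase. Nothing is assumed about the cone algebras, and the Hamiltonian need not be commuting or frustration-free.
\end{abstract}

\section{Introduction}
The anyons of a gapped two-dimensional system are expected to form a unitary modular tensor category~\cite{Kitaev}. In physical terms this makes three predictions: there are finitely many types of charge, each has an antiparticle, and each non-trivial charge can be detected by braiding another one around it. The category should moreover depend only on the phase. Our aim is to derive these statements from the spectral gap.

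The mathematical setting is the sector theory of Doplicher, Haag and Roberts, adapted to spin systems by Naaijkens~\cite{Naa11}. Cha, Naaijkens and Nachtergaele~\cite{CNN} showed that almost localized, transportable endomorphisms form a braided tensor category which is stable under quasi-local dynamics. They had to assume a strong form of the split property for cones, and they asked for conditions on the Hamiltonian that imply modularity. Ogata~\cite{Ogata} then constructed a stable braided category from all cone-localized sectors, assuming approximate Haag duality. That assumption was recently simplified by Liu et al.~\cite{Liu}.

So far, duality has been verified for commuting-projector models and their phases~\cite{FN,OPR,NPW}, and under entropic conditions that fix the constant term in the area law or require it to cancel in suitable combinations~\cite{KO,LvL}. It does not follow from a gap alone, as a single non-abelian anyon destroys it~\cite{WW}. The category has been computed for solvable models, including the Levin-Wen models~\cite{BK}, and identified under the entanglement bootstrap axioms~\cite{KO}. Given duality and the split property, the two-cone index bounds the number of sectors~\cite{Naa13}, and its equality with the global dimension was left open in~\cite{LvL}. To our knowledge none of duality, finiteness or modularity was known for a general class of gapped Hamiltonians in two dimensions. For spin chains, duality and the split property do follow from the gap~\cite{Matsui}.

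We prove all of these properties for translation-invariant gapped ground states whose entropy on rectangles is bounded by a multiple of the perimeter. OpenAI has recently proved such a bound for unique gapped ground states of finite systems~\cite{OpenAI}. For thermodynamic limits of those states, translation invariance is therefore the only further hypothesis.

The argument has four steps. First, we show that axiom A1 of the entanglement bootstrap~\cite{SKK} holds at scale $\ell$ with an error $o(\ell)$. Second, we use the gap to improve this to a bound $O(1)$ on the mutual information of regions that meet only at corners. The role of corners is familiar from~\cite{BPT}, and a different amplification of a sublinear information bound appears in~\cite{OpenAI}. The improved bound yields the split property and, by a variant of the recovery argument in~\cite{LvL}, finite index. Third, we show that a violation of duality of finite index is incompatible with translation invariance, unless it disappears on shifting the cone. Finally, we adapt the theorem of Kawahigashi, Longo and M\"uger~\cite{KLM} on completely rational conformal nets to a setting without conformal or PCT symmetry.

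Section~\ref{sec:main} states the results. The entropy estimates occupy Section~\ref{sec:entropy}, and the cone algebras are treated in Section~\ref{sec:cones}. Modularity and stability are proved in Sections~\ref{sec:modular} and~\ref{sec:stability}, and Section~\ref{sec:app} gives the application to finite systems. An estimate based on Lieb-Robinson bounds is deferred to the Appendix.

\section{Assumptions and main results}\label{sec:main}
Each site of $\ZZ^2$ carries a Hilbert space of dimension $q$, with $2\le q<\infty$. For $X\subset\RR^2$ let $\cA_X$ be the $C^*$-algebra generated by the sites in $X$, and put $\cA=\cA_{\ZZ^2}$. Interactions $\Phi$ are uniformly bounded and of finite range, and we write $[H,a]=\sum_X[\Phi(X),a]$ for local $a$.

\subsection{The reference state}
\begin{assumption}[Spectral gap]\label{ass:gap}
There is $\gamma>0$ such that, for all local $a$,
\begin{equation}\label{eq:gap}
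\omega(a^*[H,a])\ge\gamma\big(\omega(a^*a)-|\omega(a)|^2\big).
\end{equation}
\end{assumption}
Equivalently, $\omega$ is a ground state whose GNS Hamiltonian has kernel $\CC\Omega$ and no spectrum in $(0,\gamma)$. Such a state is pure. We identify $\cA$ with its image on the GNS space $\cH$ and put $\cR(X)=\cA_X''$. Since $\cR(X)\vee\cR(X^c)=\cB(\cH)$, each $\cR(X)\subset\cR(X^c)'$ is an irreducible inclusion of factors.

Let $S(X)$ be the entropy of $\omega$ on a finite set $X$. For an arbitrary set $Y$ disjoint from $X$, the conditional entropy $S(X|Y)$ is the decreasing limit over finite subsets of $Y$. We put $I(X:Y)=S(X)-S(X|Y)$ and $I(X:Y|Z)=S(X|Z)-S(X|Y\cup Z)$. If $Y$ is cofinite, then $\cH=\cH_{Y^c}\otimes\cH_Y$ with $\cR(Y)=\cB(\cH_Y)$, and these are the usual quantities for the vector $\Omega$. We use strong subadditivity freely, as well as the continuity bound~\cite{Winter}
\begin{equation}\label{eq:afw}
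|S(X|Y)_\varphi-S(X|Y)_\psi|\le C|X|\,\|\varphi-\psi\|^{1/2}.
\end{equation}

\begin{assumption}[Translation invariance and area law]\label{ass:area}
The state $\omega$ is translation invariant, and $S(Q)\le C_0(a+b)$ for every $a\times b$ rectangle $Q$.
\end{assumption}

The link between these assumptions and the cone algebras is the quantity
\[
\kappa(\ell)=\sup\big(S(Q|A)+S(Q|B)\big).
\]
Here $Q$ runs over the $\ell\times\ell$ squares, and $A,B$ over the ways of dividing the four adjacent translates of $Q$ into two groups. Suppose that $Z$ is a union of squares other than $Q$ in the grid generated by $Q$, and that $Y$ avoids $Z$, $Q$ and the four neighbors. Strong subadditivity and weak monotonicity then give
\begin{equation}\label{eq:kappa}
I(Q:Y|Z)\le\kappa(\ell).
\end{equation}

\subsection{Superselection structure}
A \emph{cone} $\Lambda$ is an open angular sector with any apex and with opening angle in $(0,2\pi)$. The cone $\Lambda_\eps$ is obtained by turning both boundary rays outward by $\eps$. \emph{Approximate Haag duality} is the condition
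\begin{equation}\label{eq:ahd}
\cR(\Lambda^c)'\subset\cR(\Lambda_\eps)\qquad\text{for all cones $\Lambda$ and all small $\eps>0$}.
\end{equation}
It is equivalent to the original definition of~\cite{Ogata}, by~\cite[Thm.~2.5]{Liu}. A \emph{sector} is a representation of $\cA$ whose restriction to $\cA_{\Lambda^c}$ is unitarily equivalent to that of the reference representation, for every cone $\Lambda$. Under Assumption~\ref{ass:gap} and~\eqref{eq:ahd}, the sectors form a braided tensor $C^*$-category $\cC(\omega)$~\cite{Ogata}, which we describe in Section~\ref{sec:modular}. A unitary braided fusion category is \emph{modular} if the unit is the only simple object having trivial monodromy with all objects.

\begin{thm}\label{thm:main}
Suppose that $\omega$ satisfies Assumptions~\ref{ass:gap} and~\ref{ass:area}.
\begin{enumerate}[(i)]
\item For every cone $\Lambda$ there is $x\in\ZZ^2$ with $\cR(\Lambda^c)'\subset\cR(\Lambda+x)$. In particular,~\eqref{eq:ahd} holds.
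\item For every cone $\Lambda$ and small $\eps>0$ there is a type I factor between $\cR(\Lambda)$ and $\cR(\Lambda_\eps)$.
\item If $E$ is a finite union of cones with a common apex, then $\cR(E)\subset\cR(E^c)'$ has finite index.
\item There are finitely many irreducible sectors up to equivalence, and every sector is a direct sum of irreducible ones. The finite direct sums form a unitary modular tensor category. Its simple objects $\rho$ satisfy
\[
\sum_\rho d(\rho)^2=[\cR(E^c)':\cR(E)],
\]
where $E$ is a union of two disjoint cones with a fixed apex outside $\ZZ^2$, for almost every choice of the four boundary rays.
\end{enumerate}
\end{thm}

Part (i) cannot be strengthened to exact duality, which fails for some cones in the cluster state~\cite{Liu}. Nor can translation invariance be omitted from it~\cite{WW}. The other parts need less.

\begin{thm}\label{thm:general}
Suppose that $\omega$ satisfies Assumption~\ref{ass:gap} and that $\kappa(\ell)=o(\ell)$. Then (ii) and (iii) hold. If~\eqref{eq:ahd} holds as well, then so does (iv).
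\end{thm}

\subsection{Stability}
We call an automorphism $\alpha$ of $\cA$ \emph{quasi-local} if there is a function $f$, decaying faster than any power, such that
\begin{equation}\label{eq:ql}
\|[\alpha(a),b]\|\le\|a\|\|b\|\sum_{x\in X,\,y\in Y}f(|x-y|),\qquad a\in\cA_X,\ b\in\cA_Y,\ X\cap Y=\emptyset.
\end{equation}
The spectral flow of a smooth gapped path of Hamiltonians has this property~\cite{BMNS}.

\begin{thm}\label{thm:stab}
Let $\omega$ be as in Theorem~\ref{thm:main}. Let $\alpha$ be quasi-local, and suppose that $\omega\circ\alpha$ satisfies Assumption~\ref{ass:gap} for some interaction. Then $\omega\circ\alpha$ satisfies~\eqref{eq:ahd}, and $\cC(\omega\circ\alpha)$ is unitarily braided equivalent to $\cC(\omega)$. In particular, both states have the same modular category of anyons.
\end{thm}
Once~\eqref{eq:ahd} is known for $\omega$, this is essentially~\cite[Prop.~1.3, Thm.~6.1]{Ogata}. We include a proof that keeps track of the braiding.

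\section{Entropy estimates for translation-invariant states}\label{sec:entropy}
In this section Assumptions~\ref{ass:gap} and~\ref{ass:area} are in force, and $Q_\ell$ is an $\ell\times\ell$ square. Our goal is to show that $\kappa(\ell)=o(\ell)$. If $X_1,\dots,X_k$ are disjoint finite sets and $Y_1,\dots,Y_k$ avoid all of them, subadditivity of the conditional entropy gives
\begin{equation}\label{eq:super}
I\Big(\bigcup_jX_j:\bigcup_jY_j\Big)\ge\sum_j\Big(I(X_j:Y_j)-I(X_j:X_1\cup\dots\cup X_{j-1})\Big).
\end{equation}

We begin with regions whose distance is a large multiple of their size. The concentration of the entanglement spectrum used here is known~\cite{AHS,OpenAI}.

\begin{lemma}\label{lem:far}
There is an integer $K$ such that $\beta(\ell)\equiv I\big(Q_\ell:\{y:\dist(y,Q_\ell)\ge K\ell\}\big)=O(\sqrt\ell)$.
\end{lemma}
\begin{proof}
Let $\Omega=\sum_i\sqrt{p_i}\,e_i\otimes f_i$ be the Schmidt decomposition for $Q=Q_\ell$, and let $G=\sum_ig_i|e_i\rangle\langle e_i|$ with $g_i=-\log p_i$. For an interaction term $h$,
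\[
\omega([G,[h,G]])=-\sum_{i,j}(g_i-g_j)^2\sqrt{p_ip_j}\,\langle e_i\otimes f_i,h\,e_j\otimes f_j\rangle .
\]
This vanishes unless $h$ meets both $Q$ and $Q^c$. There are $O(\ell)$ such terms, each a sum of boundedly many bounded products $a\otimes b$. We have $(g_i-g_j)^2\sqrt{p_ip_j}\le3(p_i+p_j)$, and the row and column sums of $|a_{ij}b_{ij}|$ are at most $\|a\|\|b\|$. So each term contributes $O(1)$, and by~\eqref{eq:gap} the variance of $G$ is $O(\ell)$.

Let $P$ project onto the $e_i$ with $g_i\le S(Q)+\ell$. Its rank is at most $e^{(2C_0+1)\ell}$, and $p\equiv1-\omega(P)=O(1/\ell)$. Pinching by $P$ preserves both marginals and raises the joint entropy by at most $\log2$. Hence
\[
\beta(\ell)\le2\log2+(1-p)I_0+pI_1,
\]
where $I_0$ and $I_1$ are the mutual informations of the states conditioned on $P$ and on $1-P$. Bounding $I_1$ by twice the entropy on $Q$ gives
\[
pI_1\le2\omega(G(1-P))\le2\big(p\,\omega(G^2)\big)^{1/2}=O(\sqrt\ell).
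\]
By exponential clustering~\cite{NS} there is $\xi$ such that $|\omega(ab)-\omega(a)\omega(b)|\le C\ell^2e^{-K\ell/\xi}\|a\|\|b\|$ for $a\in\cA_Q$ and $b$ supported at distance at least $K\ell$. Apply this to the matrix units on the range of $P$. If $K>(4C_0+2)\xi$, the state conditioned on $P$ is exponentially close to a product state. Thus $I_0\to0$ by~\eqref{eq:afw}.
\end{proof}

The next lemma reduces the separation to a constant, provided it is along a straight line. The reason is that correlations at different scales add up, while the area law bounds their sum.

\begin{lemma}\label{lem:straight}
Let $\eta(t)=\limsup_\ell\ell^{-1}\max_UI(Q_\ell:U)$, where $U$ runs over the half-planes with horizontal or vertical boundary at distance at least $t$ from $Q_\ell$. Then $\eta(t)\to0$ as $t\to\infty$.
\end{lemma}
\begin{proof}
The four orientations are treated alike. Let $U_t=\RR\times[t,\infty)$ and $\Sigma=[0,n)\times(-h,0]$. Both $S(\Sigma)$ and $S(\Sigma|U_t)$ are subadditive in $n$, so $\lim_nI(\Sigma:U_t)/n$ exists. It increases with $h$ to a limit $m(t)\le2C_0$, and $m(t)$ decreases with $t$.

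Place $k$ squares of side $\ell\le h$ along the top of $\Sigma$, with period $(K+1)\ell$. Call their union $Z$ and the first of them $Q$. For $T=K\ell\ge t$,
\[
I(\Sigma:U_t)-I(\Sigma:U_T)=I(\Sigma:U_t\setminus U_T|U_T)\ge I(Z:U_t\setminus U_T|U_T)=I(Z:U_t)-I(Z:U_T).
\]
By~\eqref{eq:super}, $I(Z:U_t)\ge k(I(Q:U_t)-\beta(\ell))$. By the chain rule, $I(Z:U_T)\le k\beta(\ell)$. Taking $n\to\infty$ and then $h\to\infty$ gives
\[
I(Q:U_t)\le(K+1)\ell\,\big(m(t)-m(K\ell)\big)+2\beta(\ell).
\]
So $\limsup_\ell I(Q:U_t)/\ell\le(K+1)(m(t)-m(\infty))$, which tends to zero with $t\to\infty$.
\end{proof}

Let $s_h(w)=\lim_nS([0,n)\times[0,w))/n$ be the entropy per unit length of a horizontal strip. It is concave, non-negative and bounded, so it increases to a limit $\sigma_h$. Two adjacent strips of width $w$ have mutual information $2s_h(w)-s_h(2w)$ per unit length. This number is at most $\sigma_h$ and tends to $\sigma_h$. Define $s_v$ and $\sigma_v$ in the same way for vertical strips.

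\begin{prop}\label{prop:kappa}
Under Assumptions~\ref{ass:gap} and~\ref{ass:area}, $\kappa(\ell)=o(\ell)$.
\end{prop}
\begin{proof}
We first bound $S(Q_\ell)$. Let $R$ be a rectangle of width $a\in\{\ell,2\ell\}$ and height $\ell$, and let $R'$ be the adjacent translate above it. Apply~\eqref{eq:super} to a long row of copies of this pair, separated by gaps $t$. Lemma~\ref{lem:straight} gives
\[
(a+t)\sigma_h\ge I(R:R')-2\ell\big(\eta(t)+o(1)\big).
\]
As $t$ is arbitrary, $I(R:R')\le a\sigma_h+o(\ell)$. The same holds for vertical contacts. Doubling $Q_\ell$ first horizontally and then vertically, we find
\[
S(Q_{2\ell})\ge4S(Q_\ell)-2\ell(\sigma_h+\sigma_v)-o(\ell).
\]
Thus the bounded sequence $u(\ell)=S(Q_\ell)/\ell-\sigma_h-\sigma_v$ obeys $u(2\ell)\ge2u(\ell)-o(1)$. Hence $\limsup u\le0$, that is,
\begin{equation}\label{eq:upper}
S(Q_\ell)\le(\sigma_h+\sigma_v)\ell+o(\ell).
\end{equation}

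Now let $Q,A,B$ be as in the definition of $\kappa$, and fix $w$ and $t$. For each side $e$ of $Q$, let $T_e\subset Q$ be the strip of width $w$ along $e$, shortened by $w+t$ at both ends. Let $T_e'$ be its mirror image in the neighboring square. Order the sides as left, right, bottom, top. Each $T_e$ is then at distance at least $t$ from a half-plane containing the earlier ones. We apply~\eqref{eq:super} once to the sides facing $A$ and once to those facing $B$:
\[
I(Q:A)+I(Q:B)\ge\sum_eI(T_e:T_e')-3\ell\big(\eta(t)+o(1)\big).
\]
Divide by $\ell$, let $\ell\to\infty$, and then let $w,t\to\infty$. The right side tends to $2(\sigma_h+\sigma_v)$. Since $S(Q|A)+S(Q|B)=2S(Q)-I(Q:A)-I(Q:B)$, the claim follows from~\eqref{eq:upper}.
\end{proof}

\section{Structure of the cone algebras}\label{sec:cones}
We now assume only Assumption~\ref{ass:gap} and $\kappa(\ell)=o(\ell)$. Translation invariance returns in Section~\ref{sec:duality}.

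\subsection{Regions that meet at corners}
\begin{prop}\label{prop:corner}
Given $n\in\mathbb N$ and $\delta\in(0,1]$, there are constants $C_1$ and $R_0$ with the following property. Let $P\subset\RR^2$ consist of at most $n$ points, and put $d(z)=\dist(z,P)$. Let $X$ be finite and $Y$ cofinite and disjoint from $X$, with
\begin{equation}\label{eq:pinch}
|x-y|\ge\delta\,d(x)\qquad(x\in X,\ y\in Y).
\end{equation}
Then $I(X:Y)\le C_1$. If $d\ge R_0$ on $X$, then $I(X:Y)\le1/2$.
\end{prop}
\begin{proof}
Put $L=10^4/\delta^2$. For $\ell$ a power of two, let $t_\ell(z)=\sqrt{\ell(d(z)+L\ell)}$. This function is at least $100\ell$, has Lipschitz constant at most $1/200$, and satisfies $t_{2\ell}\ge\sqrt2\,t_\ell$. Define the lattice sets
\[
X_\ell=\{z:d(z)\ge L\ell,\ \dist(z,X)\le t_\ell(z)\},\qquad Y_\ell=\{z:\dist(z,Y)\le t_\ell(z)\},
\]
and put $i_\ell=I(X_\ell:Y_\ell)$. On $X_\ell$ we have $t_\ell\le d/70$. Hence $X_\ell$ is finite, and it is empty for large $\ell$. We bound $i_\ell$ by downward induction. Throughout, $\ell\ge\ell_0$, where $\ell_0$ is large but independent of $P$, $X$ and $Y$.

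\emph{Step 1: a larger pair of regions.} Let $X^+$ be the union of the squares of the $\ell$-grid that contain a site $z$ with $\dist(z,X_\ell)\le t_\ell(z)/10$. Every $z\in X^+$ is within $t_\ell(z)/5$ of $X_\ell$. Therefore
\[
d(z)\ge L\ell/2,\qquad\dist(z,X)\le t_{2\ell}(z),\qquad t\equiv t_{2\ell}(z)\le\delta\,d(z)/22.
\]
If $z$ were within $t$ of $Y_{2\ell}$, there would be $x\in X$ and $y\in Y$ with $|x-z|\le t$ and $|x-y|\le4t$, contrary to~\eqref{eq:pinch}. So $\dist(X^+,Y_{2\ell})>100\ell$.

The squares of $X^+$ that lie in $\{d\ge2L\ell\}$ are contained in $X_{2\ell}$. There are at most $N=n(4L+2)^2$ other squares. Adding these one at a time and using~\eqref{eq:kappa}, we get
\[
I(X^+:Y_{2\ell})\le i_{2\ell}+N\kappa(\ell).
\]

\emph{Step 2: use of the gap.} An interaction term contained in neither $X^+$ nor $Y_{2\ell}$ contains a site outside both sets. Such a site $z$ is at distance more than $t_\ell(z)/10$ from $X_\ell\cup Y_\ell$. So every site $z$ of the term is at distance at least $t_\ell(z)/20$ from $X_\ell\cup Y_\ell$. Since $t_\ell/20\ge3\ell+\sqrt d/30$, we have $\sum_{z\in\ZZ^2}e^{-t_\ell(z)/20}\le e^{-\ell}$. Lemma~\ref{lem:amp}, with $w=\ell$ and $Y^+=Y_{2\ell}$, now gives
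\[
\eps_\ell\equiv\|\omega_{X_\ell\cup Y_\ell}-\omega_{X_\ell}\otimes\omega_{Y_\ell}\|\le C\exp\big(i_{2\ell}+N\kappa(\ell)-c\ell\big).
\]

\emph{Step 3: the induction.} Write $X_\ell=A\cup D$, where $A=X_\ell\cap\{d\ge2L\ell\}\subset X_{2\ell}$ and $|D|\le N\ell^2$. The quantity $I(D:Y_\ell|A)$ vanishes in the product state. By~\eqref{eq:afw},
\[
i_\ell=I(A:Y_\ell)+I(D:Y_\ell|A)\le i_{2\ell}+CN\ell^2\eps_\ell^{1/2}.
\]
Since $\kappa(\ell)=o(\ell)$, the bound $i_{2\ell}\le e^{-c\ell/2}$ implies $i_\ell\le e^{-c\ell/4}$. Hence $i_{\ell_0}\le1/2$.

Take $R_0=L\ell_0$. Then $X\cap\{d\ge R_0\}\subset X_{\ell_0}$ and $Y\subset Y_{\ell_0}$. The remaining sites of $X$ are bounded in number, and each adds at most $2\log q$ to the mutual information.
\end{proof}

\subsection{The split property and the index}
\begin{lemma}\label{lem:infinite}
Each cone algebra $\cR(\Lambda)$ is properly infinite.
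\end{lemma}
\begin{proof}
This is known~\cite{Ogata}, and the proof is short. Otherwise the factor $\cR(\Lambda)$ has a normal tracial state $\tau$. Let $a_n$ be rank-one projections at sites going to infinity along the axis of $\Lambda$. By irreducibility, the weak cluster points of $a_n$ and of $a_n[H,a_n]$ are scalars. So $\omega$ and $\tau$ agree asymptotically on both sequences. But $\tau(a_n[H,a_n])=0$ and $\tau(a_n)=1/q$, contradicting~\eqref{eq:gap}.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $o$ be the apex of $\Lambda$. Take $P=\{o\}$ and $X=\Lambda\cap\{R_0\le|z-o|\le r\}$, and let $Y$ be the complement of $\Lambda_\eps\cap\{|z-o|\le2r\}$. Condition~\eqref{eq:pinch} holds with $\delta=\sin\eps$. Proposition~\ref{prop:corner} and Pinsker's inequality give $\|\omega_{X\cup Y}-\omega_X\otimes\omega_Y\|\le1$ for every $r$. Note also that $\cR(\Lambda_\eps)'\subset\cB(\cH_Y)$.

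Put $\Lambda^0=\Lambda\cap\{|z-o|\ge R_0\}$. The algebra $\cA_{\Lambda^0}\otimes_{\min}\cR(\Lambda_\eps)'$ acts on $\cH$ by $a\otimes b\mapsto ab$, and also on $\cH\otimes\cH$. Both are factor representations. For the first, a central element commutes with the observables in $\Lambda^0$, in $\Lambda_\eps^c$ and in $\Lambda_\eps\setminus\Lambda^0$, and so is a scalar. The states given by $\Omega$ and $\Omega\otimes\Omega$ are at distance at most $1$, so the two representations are quasi-equivalent.

This remains true on tensoring with the matrix algebra of $\Lambda\setminus\Lambda^0$. Both commutants then contain a cone algebra and so are properly infinite. Hence the equivalence is implemented by a unitary $V:\cH\to\cH\otimes\cH$. The required type I factor is $V^*(\cB(\cH)\otimes1)V$.
\end{proof}

\begin{proof}[Proof of (iii)]
Take the apex as the origin, and write $A=E\cap\ZZ^2$, $B=\ZZ^2\setminus A$, $N=\cR(A)$ and $M=\cR(B)'$. For $r>0$, let $D_A,D_B$ be the parts of $A,B$ in the disk $|z|\le r$. Let $A_r,B_r$ be their parts in the annulus $r<|z|\le2r$, and let $W$ be the exterior. By the chain rule and purity,
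\begin{align*}
I(D_A:W|A_r)&\le I(D_B:W|A_r)+I(D_A:W|A_r\cup D_B)\\
&=I(D_B:W|A_r)+I(D_A:W|B_r)\\
&\le I(D_B:A_r\cup W)+I(D_A:B_r\cup W).
\end{align*}
Let $P$ be the set of points where the boundary rays of $E$ cross the circle $|z|=r$. Both pairs in the last line satisfy~\eqref{eq:pinch} with $\delta=1/5$. Indeed, let $x\in D_B$ and $y\in A_r$ subtend an angle $\phi$. Then $d(x)\le r-|x|+r\phi$, while $|x-y|\ge\max(r-|x|,r\phi/\pi)$. For $y\in W$ we have $|x-y|\ge r\ge d(x)/2$. Thus $I(D_A:W|A_r)\le2C_1$, uniformly in $r$.

The marginal on $W$ has finite rank. By the Fawzi-Renner theorem~\cite{FR}, there is a channel from $A_r$ to $A_r\cup W$ that recovers $\omega_{D_A\cup A_r\cup W}$ from $\omega_{D_A\cup A_r}$ with fidelity $\|\sqrt\cdot\sqrt\cdot\|_1$ at least $e^{-C_1}$. The domain $\cA_{D_A\cup A_r}\otimes\cB(\cH_W)$ of the dual map contains $M$. We obtain a unital completely positive $\cA_{D_A}$-bimodule map $\Psi_r:M\to N$. Monotonicity of the fidelity gives, for each projection $p\in M$,
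\begin{equation}\label{eq:fid}
e^{-C_1}\le\omega(\Psi_r(p))^{1/2}+\omega(1-p)^{1/2}.
\end{equation}

Let $\Psi$ be a pointwise weak cluster point of $\Psi_r$ as $r\to\infty$. It is a bimodule map over the local observables in $A$, and it satisfies~\eqref{eq:fid}. If $\omega\circ\Psi$ were singular, it would vanish on a net of projections increasing to $1$, contradicting~\eqref{eq:fid}. So the normal part $\Psi_{\mathrm n}$ of $\Psi$ is non-zero. It is again a bimodule map over the local observables in $A$, and hence over $N$ by normality. Therefore $\Psi_{\mathrm n}(1)$ is a positive scalar, and a multiple of $\Psi_{\mathrm n}$ is a normal conditional expectation $\cE:M\to N$. It is faithful because $N'\cap M=\CC$.

Exchanging $A$ and $B$ gives a faithful normal conditional expectation $N'\to M'$. For an irreducible inclusion, faithful normal semifinite operator-valued weights are unique up to a scalar~\cite{Haagerup}. Hence the dual weight $\cE^{-1}:N'\to M'$ is bounded, which is the definition of finite index~\cite{Kosaki}.
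\end{proof}

\subsection{Haag duality}\label{sec:duality}
We recall three facts about irreducible inclusions of finite index~\cite{Kosaki,Longo}. The normal conditional expectation is unique. Each intermediate algebra is a factor, and the index is multiplicative. A proper inclusion has index at least $2$.

\begin{proof}[Proof of (i)]
Choose $x\in\ZZ^2$ such that the cones $\Lambda^n=\Lambda-nx$, $n\in\ZZ$, increase, cover the plane and have empty intersection. Put $N_n=\cR(\Lambda^n)$ and $M_n=\cR((\Lambda^n)^c)'$. Translations are implemented by unitaries that fix $\Omega$, and translation by $-x$ raises the index $n$ by one.

The algebras $M_n\cap N_{n+k}$ lie between $N_n$ and $M_n$ and increase with $k\ge0$. By (iii) they are constant for $k\ge k_0$, where $k_0$ does not depend on $n$. Call the limit $P_n$, and let $\cE_n:M_n\to P_n$ be the normal conditional expectation.

We claim that $\cE_{n+1}$ restricts to $\cE_n$. An element $y\in M_n$ commutes with $\cA_{\Lambda^{n+1}\setminus\Lambda^n}\subset P_{n+1}$. Hence so does $\cE_{n+1}(y)$, which also commutes with $\cA_{(\Lambda^{n+1})^c}$. Therefore
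\[
\cE_{n+1}(y)\in M_n\cap N_{n+1+k_0}=P_n.
\]
Since $P_n\subset P_{n+1}$, uniqueness proves the claim. Uniqueness also shows that the $\cE_n$ are translates of one another.

Let $\psi=\omega-\omega\circ\cE_0$ on $M_0$. By translation invariance and the claim, $\|\psi\|=\|\psi|_{M_{-n}}\|$ for all $n\ge0$. The algebras $M_{-n}$ decrease to $\cA'=\CC$, and $\psi$ is normal with $\psi(1)=0$. By weak compactness of the unit ball, $\|\psi|_{M_{-n}}\|\to0$. Thus $\psi=0$, and $\omega\circ\cE_n=\omega$ on $M_n$ for all $n$.

Now take $y\in M_0$ and put $y_0=y-\cE_0(y)$. Any local $a$ and $b$ belong to $P_n$ for large $n$, so
\[
\langle a\Omega,y_0b\Omega\rangle=\omega(\cE_n(a^*y_0b))=\omega(a^*\cE_0(y_0)b)=0.
\]
Hence $y_0=0$, and $M_0=P_0\subset\cR(\Lambda-k_0x)$.

Finally, the set $F$ of sites in $(\Lambda-k_0x)\setminus\Lambda_\eps$ is finite and lies in $\Lambda^c$. So $M_0\subset(\cR(\Lambda_\eps)\otimes\cA_F)\cap\cA_F'=\cR(\Lambda_\eps)$, which is~\eqref{eq:ahd}.
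\end{proof}

\section{Modularity of the superselection structure}\label{sec:modular}
In this section we assume Assumption~\ref{ass:gap}, approximate Haag duality, (ii) and (iii), and we prove (iv). Together with Proposition~\ref{prop:kappa} and Section~\ref{sec:cones}, this establishes Theorems~\ref{thm:main} and~\ref{thm:general}. The strategy is that of~\cite{KLM}. For index theory and for dimensions and conjugates of endomorphisms we refer to~\cite{Longo,LR}.

\subsection{A net on the circle}
Fix an apex $o\notin\ZZ^2$. For an open arc $I$ of directions, let $\Lambda_I$ be the corresponding cone. We abbreviate $\cR(I)=\cR(\Lambda_I)$ and $\cA_I=\cA_{\Lambda_I}$, and we write $I'$ for the interior of the complementary arc. The following is a two-parameter version of~\cite[Lemma~2.4]{Liu}.

\begin{lemma}
Let $\Theta$ be a sequence of independent, uniformly distributed directions. Almost surely $\Theta$ is dense, no ray from $o$ in a direction of $\Theta$ contains a site, and $\cR(I')=\cR(I)'$ for all arcs with endpoints in $\Theta$.
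\end{lemma}
\begin{proof}
Only the last statement needs proof. For a normal functional $\psi$ on $\cB(\cH)$, let $f_\psi(s,t)$ be the norm of its restriction to $\cR((s,t))$. This function is lower semicontinuous, and it is monotone along each line $u\mapsto(s-u,t+u)$. By Fubini's theorem, for almost every $(s,t)$,
\[
f_\psi(s,t)=\lim_{u\downarrow0}f_\psi(s-u,t+u)
\]
for all $\psi$ in a countable dense set, and hence for all $\psi$. For such $I=(s,t)$,~\eqref{eq:ahd} shows that a normal functional vanishing on $\cR(I)$ also vanishes on $\cR(\Lambda_I^c)'$. So these two algebras coincide.
\end{proof}

Fix such a $\Theta$. From now on all arcs have endpoints in $\Theta$. If a point of $\Theta$ divides an arc $\tilde I$ into $I$ and $L$, then $\cR(\tilde I)=\cR(I)\vee\cR(L)$. The same additivity for the complementary arcs gives
\begin{equation}\label{eq:rel}
\cR(\tilde I)\cap\cR(L)'=\cR(I).
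\end{equation}

By Lemma~\ref{lem:infinite}, a representation on a non-zero separable Hilbert space is a sector if and only if it extends normally to each $\cR(I)$. Indeed, the extensions are then faithful with properly infinite commutants, and every cone lies in some $\Lambda_I$ up to finitely many sites. In particular, subrepresentations of sectors are sectors.

A unital normal endomorphism $\rho$ of $\cR(I)$ defines a representation of $\cA$ by $\pi_\rho(ab)=\rho(a)b$, for $a\in\cA_I$ and $b\in\cA_{I'}$. By duality, $\Hom(\pi_\rho,\pi_\sigma)=\Hom(\rho,\sigma)\subset\cR(I)$, and every sector is equivalent to some $\pi_\rho$. Let $\cC_I$ consist of those $\rho$ for which $\pi_\rho$ is a sector. We use the following standard description of $\cC(\omega)$; see~\cite{Ogata,Bhardwaj} and~\cite[Remark~2.7]{Liu}. The category $\cC_I$, with composition as tensor product, represents $\cC(\omega)$. For $I\subset\tilde I$, normal extension is an equivalence $\cC_I\to\cC_{\tilde I}$. The braiding $c$ is the natural family with $c_{\rho,\sigma}=1$ whenever $\rho$ is localized in an arc strictly to the left of one in which $\sigma$ is localized.

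\subsection{The two-cone inclusion}
Divide the circle into consecutive arcs $I_1,J_1,I_2,J_2$, and let $E$ denote the ordered pair $(I_1,I_2)$. Put $P_i=\cR(I_i)$ and
\[
N=P_1\vee P_2\ \subset\ M=(\cR(J_1)\vee\cR(J_2))'.
\]
By (ii) we may identify $N$ with $P_1\,\overline\otimes\,P_2$. By (iii) the inclusion has finite index $\mu$. Let $\cE:M\to N$ be the conditional expectation. Since $N$ is properly infinite, there is $m\in M$ with
\begin{equation}\label{eq:basis}
\cE(m^*m)=1,\qquad mm^*=\mu1,\qquad y=m\,\cE(m^*y)\quad(y\in M).
\end{equation}
It is unique up to right multiplication by a unitary in $N$. The map $\theta(a)=\cE(m^*am)$ is the dual canonical endomorphism of $N$, and $d(\theta)=\mu$.

For $\rho\in\cC_{I_1}$ and $\sigma\in\cC_{I_2}$, the intertwiners from $\pi_\rho$ to $\pi_\sigma$ are exactly the $T\in M$ with $T(\rho\otimes\id)(a)=(\id\otimes\sigma)(a)T$ for $a\in N$. The map $T\mapsto\cE(m^*T)$ therefore gives the Frobenius isomorphism
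\begin{equation}\label{eq:frob}
\Hom(\pi_\rho,\pi_\sigma)\cong\Hom\big(\rho\otimes\id,\ \theta\circ(\id\otimes\sigma)\big).
\end{equation}

\begin{lemma}\label{lem:atomic}
Every sector is a direct sum of irreducible sectors.
\end{lemma}
\begin{proof}
Represent the sector by $\rho$ localized in an arc $I_0$ with closure inside $I_1$, and also by $\rho'\in\cC_{I_2}$. Let $T\in M$ be a unitary intertwiner from $\pi_\rho$ to $\pi_{\rho'}$. The commutant $Z=\pi_\rho(\cA)'$ lies in $\cR(I_0)$, and $TZT^*=\rho'(P_2)'\cap P_2$.

For $a\in P_1$, the operator $TaT^*$ commutes with $TP_2T^*=\rho'(P_2)$, and hence so does $\cE(TaT^*)$. If $\varphi$ is a normal state on $P_1$, it follows that
\[
a\mapsto T^*\big[(\varphi\otimes\id)\cE(TaT^*)\big]T
\]
is a normal conditional expectation of $P_1$ onto $Z$. By (ii) there is a type I factor between $\cR(I_0)$ and $P_1$, and we restrict the expectation to it. The range of a normal conditional expectation on a type I factor is atomic~\cite{Tomiyama}. So $Z$ is a direct sum of type I factors.
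\end{proof}

\begin{lemma}\label{lem:theta}
There are finitely many irreducible $\rho_j\in\cC_{I_1}$ and $\sigma_j\in\cC_{I_2}$, all of finite dimension, such that $\theta\cong\bigoplus_j\rho_j\otimes\sigma_j$.
\end{lemma}
\begin{proof}
Define a representation of $\cA\otimes\cA$ on $\cH\otimes\cH$ by
\[
\Pi_E(a_1b_1\otimes a_2b_2)=\theta(a_1\otimes a_2)(b_1\otimes b_2),\qquad a_i\in\cA_{I_i},\ b_i\in\cA_{I_i'}.
\]
Its equivalence class does not depend on $m$. We show that it does not depend on $E$ either.

Let $\tilde E$ arise from $E$ by extending $I_1$ or $I_2$ over an adjacent arc $L$, keeping the closures disjoint, and mark the corresponding objects with a tilde. For $y\in M$, the element $\tilde\cE(y)\in\tilde N$ commutes with $\cR(L)$. By~\eqref{eq:rel} it lies in $N$. Thus $\tilde\cE|_M=\cE$, and the Pimsner-Popa characterization of the index gives $\mu\le\tilde\mu$. Passing to commutants preserves the index and replaces $(I_1,I_2)$ by $(J_1,J_2)$. Since the latter pair has shrunk, the same argument gives $\tilde\mu\le\mu$.

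Let $e$ be the Jones projection of $\tilde N\subset\tilde M$. Then $mem^*$ is a projection, and the dual expectation sends it to $mm^*/\tilde\mu=1$. Hence $mem^*=1$, which means that $m$ satisfies~\eqref{eq:basis} for $\tilde E$ too. With this choice $\tilde\theta$ extends $\theta$. It is the identity on $\cR(L)$, because $m$ commutes with $\cR(L)$. So $\Pi_{\tilde E}=\Pi_E$.

Any two ordered pairs are connected by such moves and their inverses, so there is a single class $\Pi$. Now $\Pi_E$ is normal on $\cR(I_1)$ in the first factor and on $\cR(I_2)$ in the second, and either arc can be chosen freely. Therefore the restrictions of $\Pi$ to the two factors are sectors.

The commutant of $\Pi$ is $\theta(N)'\cap N$, which is finite dimensional. By Lemma~\ref{lem:atomic}, each irreducible summand of $\Pi$ restricts to a multiple of an irreducible sector on each factor. It is therefore of the form $\pi_{\rho_j}\otimes\pi_{\sigma_j}$. The intertwiners involved commute with $P_1'\otimes P_2'$ and so lie in $N$. This gives the decomposition of $\theta$, and $\sum_jd(\rho_j)d(\sigma_j)=\mu<\infty$.
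\end{proof}

\begin{proof}[Proof of (iv)]
By~\eqref{eq:frob} and Lemma~\ref{lem:theta},
\begin{equation}\label{eq:count}
\Hom(\pi_\rho,\pi_\sigma)\cong\bigoplus_j\Hom(\rho,\rho_j)\otimes\Hom(\id,\sigma_j\sigma).
\end{equation}

\emph{Finiteness and conjugates.} Represent an irreducible sector by $\rho\in\cC_{I_1}$ and by $\rho'\in\cC_{I_2}$, and take $\sigma=\rho'$ in~\eqref{eq:count}. The left side has dimension one. So for exactly one $j$ we have $\rho\cong\rho_j$ and $\rho'\cong\overline{\sigma_j}$. Hence there are finitely many irreducible sectors, and each has a conjugate which is again a sector. Their finite sums form a unitary braided fusion category.

\emph{Global dimension.} Conversely, take $\rho=\rho_j$ and $\sigma=\overline{\sigma_j}$ in~\eqref{eq:count}. This shows that $\rho_j$ and $\overline{\sigma_j}$ represent the same sector. Consequently
\[
\theta\cong\bigoplus_\rho\rho\otimes\overline{\rho'},\qquad\mu=\sum_\rho d(\rho)^2,
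\]
where each irreducible sector occurs once. As the first four points of $\Theta$ are uniformly distributed, the formula holds for almost every $E$.

\emph{Generation by transporters.} Let $M_0\subset M$ be generated by $N$ and by one unitary transporter from $\pi_\rho$ to $\pi_{\rho'}$ for each irreducible sector. The isomorphism~\eqref{eq:frob} for $N\subset M_0$ shows that its dual canonical endomorphism contains every $\rho\otimes\overline{\rho'}$. So $[M_0:N]\ge\mu$, and $M_0=M$. Applied to the pair $(J_1,J_2)$, this says that $N'$ is generated by $\cR(J_1)$, $\cR(J_2)$ and transporters from $J_1$ to $J_2$.

\emph{Non-degeneracy.} Suppose that the irreducible sector $\rho$ has trivial monodromy with every irreducible $\sigma$. Localize $\rho$, $\sigma$ and $\rho'$ strictly inside $I_1$, $J_1$ and $I_2$, and work in $\cC_{J_2'}$. Let $T$ be a unitary transporter from $\rho$ to $\rho'$. We have $c_{\rho,\sigma}=c_{\sigma,\rho'}=1$. By naturality,
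\[
1=c_{\sigma,\rho'}\,c_{\rho',\sigma}=\sigma(T)\,c_{\rho,\sigma}\,T^*=\sigma(T)T^*.
\]
If $W$ transports $\sigma$ to $J_2$, then $W\sigma(a)=aW$ for all $a\in\cR(J_2')$. Taking $a=T$ gives $WT=TW$. So $T$ commutes with all generators of $N'$, and $T\in P_1\,\overline\otimes\,P_2$. But $T$ intertwines $\rho\otimes\id$ and $\id\otimes\rho'$, which forces $\rho\cong\id$.
\end{proof}

\section{Stability of the superselection structure}\label{sec:stability}
As in~\cite{CNN}, we work with almost localized objects, since this notion is insensitive to $\alpha$. We write $B_n$ for the disk of radius $n$ about $o$, and $J\Subset I$ if the closure of $J$ lies in $I$. A superscript $+$ denotes a slight widening of an arc or cone.

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
We realize $\omega\circ\alpha$ on $\cH$ through $\alpha$. There are then two nets on $\cH$, namely $\cA_X$ and $\alpha(\cA_X)$. A representation $\pi$ for the first corresponds to $\pi\circ\alpha$ for the second.

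If $\|[y,b]\|\le\eta\|b\|$ for all $b\in\cA_X$, averaging over unitaries shows that $y$ is within $\eta$ of $\cR(X)'$, and within $\eta$ of $\cA_{X^c}$ when $y\in\cA$. Let $X$ be a cone or the complement of one. By~\eqref{eq:ql}, for each finite $F$ and $\eta>0$ there is a finite $F'$ such that:
\begin{enumerate}[(a)]
\item the unit ball of $\cA_{X\cup F}$ is within $\eta$ of $\alpha(\cA_{X^+\cup F'})$;
\item the unit ball of $\cA_{X\setminus F'}$ is within $\eta$ of $\alpha(\cA_{X^+\setminus F})$.
\end{enumerate}
Both statements also hold for the weak closures, and with the nets exchanged.

\emph{Duality.} Let $y$ commute with $\alpha(\cA_{\Lambda^c})$. By (b) it almost commutes with $\cA_{\Lambda_\eps^c\setminus F'}$. By~\eqref{eq:ahd} and (a) it is then close to $\alpha(\cA_{\Lambda_{3\eps}\cup F''})''$ for some finite $F''$. The partial trace over $\alpha(\cA_{F''\setminus\Lambda_{3\eps}})$ fixes $y$, so $y\in\alpha(\cA_{\Lambda_{3\eps}})''$. This is~\eqref{eq:ahd} for $\omega\circ\alpha$. We may thus choose $\Theta$ to work for both nets.

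\emph{Tensor product.} For an arc $I$, let $\mathfrak B(I)$ be the norm closure of the union of the algebras $\cR(\Lambda_J\cup F)$, with $J\Subset I$ and $F$ finite. By (a) it is the same for both nets. A sector $\pi$ of the first net extends to $\mathfrak B(I)$, normally on each $\cR(\Lambda_J\cup F)$. Let $y_\lambda\to y$ weakly in the unit ball of $\alpha(\cA_{\Lambda_J\cup F})''$. Approximate $y_\lambda$ within $\eta$ in $\cR(\Lambda_{J^+}\cup F')$ and pass to a convergent subnet. This shows that every cluster point of $\pi(y_\lambda)$ is within $2\eta$ of $\pi(y)$. So the extension is normal for the second net too. By symmetry, the two nets have the same sectors and the same extensions.

Fix $I$. Let $\cD$ be the category of sectors $\pi$ on $\cH$ that are \emph{almost localized} in some $J\Subset I$, meaning that $\pi-\id$ tends to zero in norm on $\cA_{\Lambda_J^c\setminus B_n}$ as $n\to\infty$. By (b), $\cD$ is the same for both nets. By averaging and~\eqref{eq:ahd}, intertwiners between objects almost localized in $J$ lie in $\mathfrak B(J^+)$. Each object is thus of the form $\Ad w\circ\pi_\rho$, with $\rho\in\cC_J$ and $w\in\mathfrak B(J^+)$ unitary, and each representation of this form is in $\cD$. So $\cD$ is a tensor category of endomorphisms of $\mathfrak B(I)$. The strictly localized objects of either net form an equivalent full tensor subcategory.

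\emph{Braiding.} The braiding of each net extends to $\cD$ by naturality. Let $\rho,\sigma\in\cD$, with $\sigma$ almost localized in $K$. Choose $J$ with $J^+\Subset I$ strictly to the left of $K^+$. Call a sequence of unitaries $u_n$ \emph{admissible} if $\rho_n=\Ad u_n\circ\rho$ is in $\cD$ and $\rho_n-\id\to0$ in norm on $\cA_{\Lambda_J^c\cup F}$ for every finite $F$. We claim that
\begin{equation}\label{eq:braid}
c_{\rho,\sigma}=\lim_n\sigma(u_n^*)u_n
\end{equation}
for every admissible sequence. By naturality it suffices to show that $c_{\rho_n,\sigma}\to1$.

Choose $\tilde\rho_n\cong\rho$ strictly localized in $\Lambda_J\setminus B_n$. In particular, admissible sequences exist. Write $\sigma=\Ad w\circ\sigma_0$ with $\sigma_0\in\cC_K$ and $w\in\mathfrak B(K^+)$. Then $c_{\tilde\rho_n,\sigma}=w\tilde\rho_n(w^*)\to1$. Let $t_n$ be a unitary intertwiner from $\tilde\rho_n$ to $\rho_n$. It asymptotically commutes with $\cA_{\Lambda_J^c\cup F}$, so its distance from $\cR(\Lambda_{J^+}\setminus F)$ tends to zero for every $F$. Hence $\sigma(t_n)-t_n\to0$, and
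\[
c_{\rho_n,\sigma}=\sigma(t_n)\,c_{\tilde\rho_n,\sigma}\,t_n^*\to1.
\]
By (a), a sequence admissible for the second net and a smaller arc is admissible for the first. So~\eqref{eq:braid} shows that the two braidings agree.
\end{proof}

\begin{rem}
The almost localized, transportable endomorphisms of~\cite{CNN} are sectors, so Theorem~\ref{thm:main} applies to them without an energy condition. Indeed, given a cone $\Lambda$, such an endomorphism is equivalent to some $\rho$ with $\rho-\id\to0$ in norm on $\cA_{\Lambda\setminus B_n}$. Let $\psi$ be a vector state. The part of $\psi\circ\rho|_{\cA_\Lambda}$ that is disjoint from the reference representation keeps its norm on restriction to $\cA_{\Lambda\setminus B_n}$. It therefore vanishes, and $\rho$ is normal on $\cR(\Lambda)$.
\end{rem}

\section{Application: limits of finite gapped systems}\label{sec:app}
We use the following case of~\cite[Thm.~1.1]{OpenAI}, which is not needed elsewhere in the paper. Let a Hamiltonian on a finite box in $\ZZ^2$ have a unique ground state. Then the entropy of any set of sites is at most $C$ times the number of edges leaving it. The constant $C$ depends only on the local dimension, the range and strength of the interaction, and a lower bound on the gap.

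\begin{cor}\label{cor:finite}
Let $H_n$ be Hamiltonians on $[-n,n]^2$ with uniformly bounded range and strength, which agree with $\Phi$ on any bounded region for large $n$. Suppose that they have unique ground states and gaps at least $\gamma>0$. Then every translation-invariant weak$^*$ limit point $\omega$ of these ground states satisfies all conclusions of Theorems~\ref{thm:main} and~\ref{thm:stab}. The same holds for Hamiltonians on the spheres obtained by gluing two copies of the box along their boundaries.
\end{cor}
\begin{proof}
For local $a$ and large $n$ we have $[H_n,a]=[H,a]$. So~\eqref{eq:gap} passes to the limit, and so does the area law for each fixed rectangle.

A system on the sphere is a system on the box with local dimension $q^2$. Pass to a limit state on the two layers whose marginal on the first is $\omega$. This marginal satisfies~\eqref{eq:gap} and is therefore pure. Hence the limit is a product state between the layers, and its area law implies that of $\omega$.
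\end{proof}

The boundary terms are arbitrary, and on the sphere no gapped edge is required. Periodic states are covered by grouping sites into blocks. By Theorem~\ref{thm:stab}, the category is also preserved by perturbations along a gapped path that break translation invariance.

\section{Concluding remarks}
We have derived duality, the split property and modularity from a gap, an area law and translation invariance. The statement one would most like to have omits the area law. Corollary~\ref{cor:finite} achieves this for limits of finite gapped systems. For a state that is only known to have a gap in its GNS representation, the area law remains a hypothesis. We have not been able to remove it, because the theorem of~\cite{OpenAI} concerns finite volumes.

Our bound on the number of anyons is not explicit, since it depends on the rate at which $\kappa(\ell)/\ell$ tends to zero. The collar estimates of~\cite{OpenAI} suggest that this rate is a power law for all limits of finite gapped systems, with or without translation invariance. We have not checked this. It would make the entropic hypothesis of Theorem~\ref{thm:general} automatic for those states.

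\appendix
\section{From small mutual information to decoupling}
The following lemma uses only Assumption~\ref{ass:gap}. Its proof applies the Gaussian filter familiar from exponential clustering~\cite{NS} to one and to two copies of the system.

\begin{lemma}\label{lem:amp}
There are constants $c,C>0$ with the following property. Let $X\subset X^+$ and $Y\subset Y^+$, where $X^+$ is finite and $Y^+$ is cofinite and disjoint from $X^+$. Let $Z$ be the union of the supports of the interaction terms contained in neither $X^+$ nor $Y^+$. If $w>0$ and $\sum_{z\in Z}e^{-\dist(z,X\cup Y)}\le e^{-w}$, then
\[
\|\omega_{X\cup Y}-\omega_X\otimes\omega_Y\|\le C\exp\big(I(X^+:Y^+)-cw\big).
\]
\end{lemma}
\begin{proof}
Let $O\in\cA_{X\cup Y}$ be self-adjoint with $\|O\|\le1$, and put $a=\omega(O)$ and $b=(\omega_X\otimes\omega_Y)(O)$. Let $\tau$ be the dynamics of $\Phi$, and let $\tau'$ be the dynamics of the terms contained in $X^+$ or in $Y^+$. Duhamel's formula and the Lieb-Robinson bound for finite-range interactions give
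\[
\|\tau_t(O)-\tau_t'(O)\|\le Ce^{v|t|-w},
\]
with a constant $v>0$. Let $g$ be the centered Gaussian density of variance $w/v^2$, and put
\[
\tilde O=\int g(t)\,\tau_t'(O)\,dt\ \in\ \cA_{X^+}\otimes\cA_{Y^+}.
\]
The gap implies $\|\int g(t)\tau_t(O)\Omega\,dt-a\Omega\|\le e^{-\gamma^2w/2v^2}$. Also $\int g(t)e^{v|t|}dt\le2e^{w/2}$. Hence $\omega((\tilde O-a)^2)\le\eta^2$, where $\eta=Ce^{-cw}$.

Next embed $\cA_{X^+}\otimes\cA_{Y^+}$ in $\cA\otimes\cA$, sending $X^+$ to the first copy and $Y^+$ to the second. This embedding intertwines $\tau'$ with $\tau'\otimes\tau'$, and it pulls $\omega\otimes\omega$ back to $\varphi=\omega_{X^+}\otimes\omega_{Y^+}$. The doubled system has the same gap, and the image of $O$ is supported over $X\cup Y$. After adjusting the constants, the same estimate gives $\varphi((\tilde O-b)^2)\le\eta^2$.

Suppose that $\eps\equiv4\eta^2/(a-b)^2\le1/2$, since otherwise $|a-b|\le\sqrt8\,\eta$. Let $p$ be the spectral projection of $\tilde O$ for the values closer to $a$ than to $b$. By Chebyshev's inequality, $\omega(p)\ge1/2$ and $\varphi(p)\le\eps$. Monotonicity of the relative entropy under the measurement of $p$ gives
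\[
I(X^+:Y^+)\ge\tfrac12\log(1/\eps)-\log2.
\]
Therefore $|a-b|\le4\eta\,e^{I(X^+:Y^+)}$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AHS} A. Anshu, A. W. Harrow, M. Soleimanifar. Entanglement spread area law in gapped ground states. \emph{Nature Phys.} 18, 2022.
\bibitem{BMNS} S. Bachmann, S. Michalakis, B. Nachtergaele, R. Sims. Automorphic equivalence within gapped phases of quantum lattice systems. \emph{Commun. Math. Phys.} 309, 2012.
\bibitem{Bhardwaj} A. Bhardwaj et al. Superselection sectors for posets of von Neumann algebras. arXiv:2410.21454.
\bibitem{BK} A. Bols, B. Kj{\ae}r. Sector theory of Levin-Wen models II: fusion and braiding. arXiv:2603.01936.
\bibitem{BPT} S. Bravyi, D. Poulin, B. Terhal. Tradeoffs for reliable quantum information storage in 2D systems. \emph{Phys. Rev. Lett.} 104, 2010.
\bibitem{CNN} M. Cha, P. Naaijkens, B. Nachtergaele. On the stability of charges in infinite quantum spin systems. \emph{Commun. Math. Phys.} 373, 2020. arXiv:1804.03203.
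\bibitem{FR} O. Fawzi, R. Renner. Quantum conditional mutual information and approximate Markov chains. \emph{Commun. Math. Phys.} 340, 2015.
\bibitem{FN} L. Fiedler, P. Naaijkens. Haag duality for Kitaev's quantum double model for abelian groups. \emph{Rev. Math. Phys.} 27, 2015.
\bibitem{Haagerup} U. Haagerup. Operator valued weights in von Neumann algebras II. \emph{J. Funct. Anal.} 33, 1979.
\bibitem{KO} K. Kato, Y. Ogata. From entanglement bootstrap to DHR theory. arXiv:2610.38821.
\bibitem{KLM} Y. Kawahigashi, R. Longo, M. M\"uger. Multi-interval subfactors and modularity of representations in conformal field theory. \emph{Commun. Math. Phys.} 219, 2001.
\bibitem{Kitaev} A. Kitaev. Anyons in an exactly solved model and beyond. \emph{Ann. Phys.} 321, 2006.
\bibitem{Kosaki} H. Kosaki. Extension of Jones' theory on index to arbitrary factors. \emph{J. Funct. Anal.} 66, 1986.
\bibitem{LvL} R. Liu, L. van Luijk. An entropic characterization of Haag duality. arXiv:2609.13550.
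\bibitem{Liu} R. Liu, L. van Luijk, P. Naaijkens, Y. Ogata, A. Stottmeister, D. Wallick, H. Wilming. Approximate Haag duality is almost exact. arXiv:2612.03617.
\bibitem{Longo} R. Longo. Index of subfactors and statistics of quantum fields I, II. \emph{Commun. Math. Phys.} 126, 1989, and 130, 1990.
\bibitem{LR} R. Longo, K.-H. Rehren. Nets of subfactors. \emph{Rev. Math. Phys.} 7, 1995.
\bibitem{Matsui} T. Matsui. Boundedness of entanglement entropy and split property of quantum spin chains. \emph{Rev. Math. Phys.} 25, 2013.
\bibitem{Naa11} P. Naaijkens. Localized endomorphisms in Kitaev's toric code on the plane. \emph{Rev. Math. Phys.} 23, 2011.
\bibitem{Naa13} P. Naaijkens. Kosaki-Longo index and classification of charges in 2D quantum spin models. \emph{J. Math. Phys.} 54, 2013.
\bibitem{NPW} P. Naaijkens, D. Penneys, D. Wallick. Local topological order, Haag duality, and reflection positivity. arXiv:2605.10693.
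\bibitem{NS} B. Nachtergaele, R. Sims. Lieb-Robinson bounds and the exponential clustering theorem. \emph{Commun. Math. Phys.} 265, 2006.
\bibitem{Ogata} Y. Ogata. A derivation of braided $C^*$-tensor categories from gapped ground states satisfying the approximate Haag duality. \emph{J. Math. Phys.} 63, 2022. arXiv:2106.15741.
\bibitem{OPR} Y. Ogata, D. P\'erez-Garc\'ia, A. Ruiz-de-Alarc\'on. Haag duality for 2D quantum spin systems. arXiv:2509.23734.
\bibitem{OpenAI} OpenAI. A two-dimensional area law from a global spectral gap. Preprint, September 24, 2026, github.com/openai/math.
\bibitem{SKK} B. Shi, K. Kato, I. H. Kim. Fusion rules from entanglement. \emph{Ann. Phys.} 418, 2020.
\bibitem{Tomiyama} J. Tomiyama. On the projection of norm one in $W^*$-algebras III. \emph{T\^ohoku Math. J.} 11, 1959.
\bibitem{WW} D. Wallick, H. Wilming. A nonabelian anyon violates Haag duality. arXiv:2609.01267.
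\bibitem{Winter} A. Winter. Tight uniform continuity bounds for quantum entropies. \emph{Commun. Math. Phys.} 347, 2016.
\end{thebibliography}
\end{document}
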